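# The topology of strong symplectic foliations in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost contact structure on a closed $(2q+1)$-manifold, $q\ge 2$, is homotopic to a strong symplectic foliation. The closed 2-form may be taken exact and all leaves may be taken dense. In particular every odd-dimensional sphere of dimension at least five carries such a foliation. We use Donaldson hypersurfaces to build a foliated manifold in the correct normal bordism class, and then carry out the necessary surgeries by Dehn twists in the leaves.

## 1. Introduction

An almost contact structure on a $(2q+1)$-manifold is a cooriented hyperplane field together with a complex structure on it. It underlies two kinds of geometry: contact structures, and codimension one foliations with symplectic leaves. Borman, Eliashberg and Murphy [BEM] solved the existence problem for contact structures. Bowden, Crowley and Stipsicz [BCS] used surgery theory to decide when a Stein fillable one exists. Smooth foliations exist in every homotopy class by the theorems of Thurston [Th2] and Meigniez [Me], but these theorems give no symplectic forms on the leaves.

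A symplectic foliation is *strong*, or *2-calibrated*, if the forms on the leaves are restrictions of a single closed 2-form. In dimension three these are the taut foliations, and Novikov's theorem excludes them when the fundamental group is finite. In higher dimensions they have been studied as the rigid counterpart of taut foliations. Donaldson's techniques apply to them [IM, MT, MPP], and so do holomorphic curves [PV, GNT].

Examples are scarce. Mitsumatsu [Mi] found a symplectic foliation of $S^5$, but it has a compact leaf and so is not strong. We know of no published strong example on a closed simply connected manifold. The known $h$-principles concern open foliated manifolds [Be] or leaves which are only conformally symplectic [BM, GT]. This leads to the analogue for foliations of the realisation problems in [BCS].

**Problem 1.1.** Which almost contact structures on closed manifolds are homotopic to strong symplectic foliations?

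We show that above dimension three there is no obstruction.

**Theorem 1.2.** *Let $(M,\varphi)$ be a closed connected almost contact manifold of dimension $2q+1\ge5$, and let $a\in H^2(M;\mathbb R)$. There are a smooth cooriented codimension one foliation $\mathcal F$ and a closed 2-form $\omega$ on $M$ such that:*

1. *$\omega$ is symplectic on every leaf and $[\omega]=a$;*
2. *the almost contact structure $(T\mathcal F,\omega)$ is homotopic to $\varphi$;*
3. *every leaf is dense.*

Since homotopy spheres are stably parallelisable, we obtain the following.

**Corollary 1.3.** *A closed manifold of odd dimension at least five admits a cooriented strong symplectic foliation if and only if it admits an almost contact structure. In particular $S^{2q+1}$, and every exotic $(2q+1)$-sphere, admits one for $q\ge2$.*

Thus Novikov's theorem has no analogue for strong symplectic foliations. The corollary also covers the exotic spheres which, by [BCS], have no Stein filling.

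The proof follows the scheme of Geiges and of [BCS]: find a geometric representative of a bordism class, then improve it by surgery. The difficulty is that a foliation can be surgered along Lagrangian spheres in its leaves [MT], and such spheres obey no $h$-principle. We obtain them from two observations.

* Every bounded piece of a leaf of a Donaldson hypersurface lies, up to homotopy, in a Milnor fibre. The large monodromy groups of these fibres let us add homology classes to a Lagrangian sphere.
* A dense leaf passes close to itself, and differences of nearby parallel cycles have prescribed linking numbers.

Together they realise every framed link that we need, for an arbitrary fundamental group.

Several ingredients are due to others. The flexibility comes from Eliashberg and Murphy [EM], in the foliated form proved by Bertelson and Meigniez [BM]. The piece $A_1$ of Section 4 is a variant of the constructions with toral automorphisms in [MNW, Hua]. Donaldson hypersurfaces were used to construct maps of non-zero degree in [FP, ACS].

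Section 2 collects definitions and the results we quote, and Section 3 studies the local topology of Donaldson hypersurfaces. Sections 4 and 5 produce a foliated manifold normally bordant to $M$. Section 6 realises framed links by Lagrangian spheres, and Section 7 proves Theorem 1.2.

## 2. Exact foliations and surgery

### 2.1. The setting

All foliations are smooth, cooriented, of codimension one and transverse to the boundary. An *exact foliation* is a foliation with a leafwise 1-form $\lambda$ such that $d\lambda$ is symplectic on every leaf. Extending $\lambda$ to the ambient manifold shows that it is strong. A boundary component is *convex* or *concave* if the leafwise Liouville field points outwards or inwards along it.

Fix $(M,\varphi)$. Put $\pi=\pi_1(M)$, and let $\xi$ be the stable complex tangent bundle defined by $\varphi$. A *manifold over $M$* is a manifold $X$ with a map $f\colon X\to M$ and a stable isomorphism $TX\cong f^*\xi$. This is a $(B,\eta)$-manifold of [BCS] with $B=M$, in tangential form. For an *exact foliation over $M$* we require the resulting stable complex structure to be homotopic to the one given by $d\lambda$. We write $\widetilde X$ for the covering induced from the universal cover of $M$.

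**Lemma 2.1.** *Let $F$ be a compact domain in a leaf of an exact foliation, with trivial holonomy. Let $h$ be a symplectomorphism of $F$ supported in its interior. Cutting along $F$ and regluing by $h$ gives an exact foliation.*

*Proof.* Moser's argument gives a foliated neighbourhood $F\times(-\delta,\delta)$ in which $d\lambda_t$ does not depend on the height $t$. Hence the leafwise symplectic form glues smoothly. The forms $h^*\lambda_t-\lambda_t$ are closed and compactly supported. Add $\chi(t)(h^*\lambda_t-\lambda_t)$ to $\lambda_t$ on one side of the cut, where $\chi$ is a cut-off function equal to $1$ near $0$. This gives a smooth primitive. ∎

Let $S$ be a parametrised Lagrangian $q$-sphere in a leaf, with Dehn twist $\tau$. Regluing by $\tau^\epsilon$, $\epsilon=\pm1$, is a surgery along $S$; see [MT]. We call its framing the *$\epsilon$-framing*. Picard–Lefschetz theory gives the following facts.

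* **(D1)** With the appropriate sign convention, the trace for $\epsilon=1$ is an almost complex cobordism from the old foliation to the new one. For $\epsilon=-1$ it is one from the new to the old.
* **(D2)** Both framings have the stable class given by $TS\otimes\mathbb C\cong T\mathcal F|_S$. They are joined by a framed regular homotopy near $S$ with self-intersection number $\pm1$.
* **(D3)** For $q$ odd, the $\epsilon$-framed push-off of $S$ differs from its push-off transverse to the leaves by a linking number $\pm1$, which depends only on $\epsilon$ and $q$.

For (D2), note that surgery on two parallel copies of $S$ creates a $(q+1)$-sphere in the trace. For equal signs it is a matching sphere, with Wall self-intersection number $\pm1$. For opposite signs this number is $0$.

### 2.2. The $h$-principles

We use the relative form of Meigniez's theorem, and Theorem B of [BM] with zero Lee form.

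**Theorem 2.2** ([Me]). *Let $E$ be a compact connected manifold of dimension at least four, foliated near $\partial E$. Suppose that this foliation extends over $E$ as a Haefliger structure, and that its tangent field extends as a cooriented hyperplane field. Then it extends to a foliation with dense leaves, whose tangent field is homotopic to the given field relative to $\partial E$.*

**Theorem 2.3** ([BM]). *Let $E$ be a compact cobordism of odd dimension at least five, with a taut foliation all of whose leaves meet both ends. Every leafwise non-degenerate 2-form is homotopic to $d\lambda$ for an exact foliation which is concave at one end and convex at the other. The contact structures on the boundary leaves are overtwisted.*

The next lemma lets us adjust the boundary.

**Lemma 2.4.** *Let $\Sigma$ be a closed foliated manifold with leaves of odd dimension at least five, and give $\Sigma\times[0,1]$ the product foliation.*

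1. *Suppose that two leafwise overtwisted contact structures are joined by a homotopy of leafwise almost contact structures. Then this homotopy is realised by an exact foliation on $\Sigma\times[0,1]$ with these structures at its ends.*
2. *Suppose that a closed transversal meets every leaf. Then any leafwise contact structure is the convex end of an exact foliation on $\Sigma\times[0,1]$ whose concave end is leafwise overtwisted.*

*Proof.* (1) By the foliated and parametric $h$-principle [BEM, Theorems 1.5 and 1.6], the homotopy can be deformed, relative to its ends, to a family of leafwise contact forms $\alpha_t$. Take $\lambda=e^{Ct}\alpha_t$ with $C$ large.

(2) The transversal has a neighbourhood which is a constant family of Darboux balls over $S^1$. By [CMP], the standard sphere is obtained from an overtwisted sphere by Weinstein handles which cancel smoothly. Take the connected sum with this overtwisted sphere in each ball, and attach the handles in a constant family over $S^1$. ∎

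### 2.3. Milnor lattices

Let $B$ be the Milnor fibre of $z_0^{a_0}+\dots+z_d^{a_d}$, where $d\ge2$ and the exponents are large and pairwise coprime. It is $(d-1)$-connected. The lattice $H=H_d(B)$ is unimodular and contains at least three orthogonal hyperbolic planes.

As a hypersurface, $B$ has a stable complex framing, the *Milnor framing*. The vanishing cycles are Lagrangian spheres whose natural stable framing is the Milnor framing. Their Dehn twists preserve this framing up to homotopy relative to $\partial B$.

For $d$ odd the framing defines a quadratic refinement $\kappa\colon H\to\mathbb Z/2$. Call $x\in H$ *isotropic* if $x\cdot x=0$ for $d$ even, or if $\kappa(x)=0$ for $d$ odd. Isotropic classes generate $H$. A *hyperbolic pair* consists of isotropic classes $e,e^*$ with $e\cdot e^*=1$.

The Dehn twists generate a group $\Gamma$ of automorphisms of $H$. It is the kernel of the real spinor norm for $d$ even [Eb], and the stabiliser of $\kappa$ for $d$ odd [Ch, Ja]. This has three consequences.

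* **(M1)** $\Gamma$ acts transitively on primitive isotropic classes.
* **(M2)** For orthogonal isotropic classes $e$ and $x$, the group $\Gamma$ contains the Eichler transvection
$$E_{e,x}(v)=v+(v\cdot e)\,x-(-1)^d(v\cdot x)\,e .$$
* **(M3)** For a hyperbolic pair $(e,e^*)$, one of $e^*\pm e$ is the class of a vanishing cycle.

## 3. Donaldson hypersurfaces

In this section $X$ is a compact exact foliation with leaves of dimension $2d+2$, where $d\ge2$.

### 3.1. Sections

Extend $\lambda$ to $X$ and let $\beta$ be a 1-form defining the foliation. The form $d(\lambda+s\beta)$ is symplectic on $X\times(-\delta,\delta)$. Choose a compatible almost complex structure which preserves $T\mathcal F$ along $X=X\times\{0\}$. Give the trivial line bundle the connection $d-ik(\lambda+s\beta)$. **All lengths are measured in $k$ times the associated metric.**

A sequence of sections is *approximately holomorphic* if its derivatives of order at most three are bounded, and its $\bar\partial$-derivative is $O(k^{-1/2})$ in $C^2$. It is *uniformly transverse* along a complex subbundle if $|s_k|+|\nabla s_k|\ge\eta>0$, with $\nabla s_k$ restricted to that subbundle and $\eta$ independent of $k$.

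**Theorem 3.1** (Donaldson [Do], Mohsen [Mo]). *Fix a compact real hypersurface. By an approximately holomorphic perturbation which is arbitrarily small in $C^3$, any approximately holomorphic sequence can be made uniformly transverse along the complex tangencies of the hypersurface, for large $k$.*

The construction is local, so the hypersurface may have boundary. We apply it to $X$, whose complex tangencies form $T\mathcal F$. The zero set $Z\subset X$ of $s_k$ is then an exact foliation with trivialised normal bundle. We call it a *Donaldson hypersurface*. If $X$ is over $M$, then so is $Z$.

Suppose that in some region $\beta=dt$ and $\lambda$ does not depend on $t$. There we use a product almost complex structure, and a section $\sigma$ on one leaf extends to the thickening as $\sigma e^{-ks^2/2}$.

### 3.2. Blocks

Let $B_L(x,r)$ denote a ball in a leaf $L$ of $X$. A *block* is a copy of a Milnor fibre as in Section 2.3, contained in $Z\cap B_L(x,r)$ for some $x$ and $r$. We require that its vanishing cycles be Lagrangian in $Z\cap L$. We also require that its Milnor framing be the framing which $Z$ inherits as a hypersurface in the ball.

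**Lemma 3.2.** *For every $r$ there is $R=R(r)\ge r$ such that the following holds for all large $k$ and all $x$ at distance more than $R$ from $\partial X$. The inclusion*
$$Z\cap B_L(x,r)\longrightarrow Z\cap B_L(x,R)$$
*is homotopic to a map into a block contained in $B_L(x,R)$. The same holds with balls in $X$ in place of balls in $L$.*

*Proof.* It suffices to treat a subsequence of any given sequence of points $x_k$ with $k\to\infty$. Use leafwise Darboux charts centred at $x_k$ and the radial gauge. A subsequence of the $s_k$ converges in $C^2_{\rm loc}$ to $g\vartheta$. Here $\vartheta$ is the Gaussian section on $\mathbb C^{d+1}$, the function $g$ is entire, and $g\vartheta$ is bounded and uniformly transverse.

Let $T$ be a Taylor polynomial which is very close to $g$ on the ball of radius $2r$. Put
$$p=T+\varepsilon\sum z_i^{a_i}+c .$$
The $a_i$ are large, pairwise coprime and greater than $\deg T$. The constants $\varepsilon\ne0$ and $c$ are tiny, and $0$ is a regular value of $p$. After a weighted rescaling of the coordinates, $p$ is a small deformation of $\sum z_i^{a_i}$. So a large compact part of $p^{-1}(0)$ is a Milnor fibre. Its vanishing cycles can be taken Lagrangian, since rescaling changes the Stein structure only by a deformation.

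Put $P=p-T'$, where $T'$ is a Taylor polynomial of $g$ of much higher degree. Then $g+P$ is close to $p$ on a ball containing this Milnor fibre, while $P$ is small on the ball of radius $2r$. After adding a tiny constant to $P$, we may assume that $0$ is a regular value of $P$ on $g^{-1}(0)$.

Choose $\rho$ so that $P\vartheta$ is $C^1$-small, compared with the constant of transversality, outside the ball of radius $\rho/2$. The hypersurfaces $\{g+tP=0\}$ are smooth along their common base locus. They are therefore smooth in the closed ball of radius $\rho$ for all but finitely many $t$ with $|t|\le2$. Join $0$ to a point very near $1$ by a path avoiding these values.

Let $\chi$ be a cut-off function supported in the ball of radius $\rho$ and equal to $1$ on the ball of radius $\rho/2$. For large $k$ and $t$ on the path, the zero sets of $s_k+t\chi P\vartheta$ form a compactly supported isotopy of symplectic hypersurfaces of $L$. The last one contains a block, and the isotopy moves $Z\cap B_L(x_k,r)$ slightly, into this block. Moser's argument carries the block back to $Z$, inside the ball of radius $\rho+1$.

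Finally, uniform transversality gives a vector field of bounded length on $Z$ which is uniformly transverse to the leaves. Its flow pushes the part of $Z$ in a ball of $X$ into a leafwise ball of comparable radius. This proves the last statement. ∎

A *local class of radius $r$* is an isotropic class in $\pi_d(Z\cap B_L(x,r))$. Isotropy is measured in a block. It depends only on the framing of $Z$ in the ball, so it is preserved by small displacements to nearby leaves.

**Corollary 3.3.** *There is a constant $r_0$ such that the following holds for large $k$, away from $\partial X$. Let $\mathcal X$ be either $X$ or one of its leaves.*

1. *Let $(Y,Y')$ be a finite pair with $\dim Y\le d$. Every map $(Y,Y')\to(\mathcal X,Z\cap\mathcal X)$ can be pushed into $Z$, relative to $Y'$, moving points by at most $r_0$.*
2. *A $d$-sphere in $Z\cap\mathcal X$ which is null-homotopic in $\mathcal X$ is a sum of local classes of radius $r_0$, for suitable base paths in $Z\cap\mathcal X$.*

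*Proof.* Subdivide so that simplices have images of diameter at most one, and push the skeleta into $Z$ in turn. The boundary of a $j$-simplex is mapped into a ball of bounded radius, and hence, up to homotopy, into a block. For $j\le d$ it is null-homotopic there, and the ambient balls are contractible. This proves (1). For (2), apply the same process to a null-homotopy. The boundaries of its $(d+1)$-simplices end up in blocks, whose homology is generated by isotropic classes. ∎

### 3.3. Free regions

The following structure will provide parallel cycles with prescribed group elements.

**Definition 3.4.** Let $X$ be a foliated manifold over $M$. A *free region* consists of sets $N_0\subset N_1\subset N$ in the interior of $X$, with $N_0$ and $N$ open and $N_1$ compact, such that:

* **(R1)** every leaf meets $N_0$;
* **(R2)** for all but countably many components $\Lambda$ of intersections of leaves with $N$, the map $\pi_1(\Lambda)\to\pi$ is trivial;
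* **(R3)** in $\widetilde X$, if a path component of the intersection of a leaf with $\widetilde N_1$ meets $\widetilde N_0$, then its closure contains $\widetilde N_0$.

A foliation with a free region has dense leaves. Indeed, the closure of a leaf is saturated and contains $N_0$.

**Lemma 3.5.** *If $X$ is closed and has a free region, then so does $Z$ for large $k$.*

*Proof.* Enlarge $N_1$ slightly inside $N$ and intersect the three sets with $Z$. Property (R2) is inherited. By Corollary 3.3(1), leafwise paths in $X$ can be followed in $Z$ within distance $r_0$, keeping fixed any endpoints on $Z$. A plaque of $X$ passing near a point of $Z$ contains a nearby point of $Z$. These two facts give (R1) and (R3). ∎

## 4. A foliated model of $M$ in dimension $2q+3$

By [BEM] we may represent $\varphi$ by a contact structure. By the theorem of Giroux and Mohsen [Gi], it is supported by an open book with a Weinstein page $W$ and a compactly supported symplectic monodromy $h$. The inclusion of a page makes $W$ a manifold over $M$.

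**Proposition 4.1.** *There is a closed exact foliation $X$ over $M$, of dimension $2q+3$, such that:*

1. *$f\colon X\to M$ is $(q+1)$-connected;*
2. *$X$ has a free region;*
3. *there is a map $j$ from $W$ to a domain without holonomy in a leaf, such that $f\circ j$ is homotopic to the inclusion $W\subset M$.*

*Proof.* Put $m=q+2$. We construct an exact foliation of dimension $2m+1$ with concave boundary. We then take a Donaldson hypersurface and fill in its boundary.

*Step 1: three foliated pieces.* Choose $\Theta\in SL(m+1,\mathbb Z)$ with eigenvalues $0<c_0<1<c_1<\dots<c_m$. Multiplication by the inverse square of a Pisot unit in a totally real field of degree $m+1$ gives such a matrix. Let $\theta_0,\dots,\theta_m$ be constant 1-forms on $T^{m+1}$ with $\Theta^*\theta_i=c_i\theta_i$.

On $T^{m+1}\times\{x\in\mathbb R^m: x_1>0\}$, consider the foliation $\theta_0=0$ and the form $\lambda=\sum_{i\ge1}x_i\theta_i$. This is an exact foliation, invariant under
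$$(p,x)\longmapsto(\Theta p,\;x_1/c_1,\dots,x_m/c_m).$$
For $i\ge2$ put $\nu_i=\log c_i/\log c_1>1$. The functions $u_i=x_ix_1^{-\nu_i}$ are invariant, and the Liouville field $\sum x_i\partial_{x_i}$ sends $u_i$ to $(1-\nu_i)u_i$. Hence the quotient of $\{\sum u_i^2\le1\}$ is a compact exact foliation
$$A_1\cong G\times D^{m-1}$$
with concave boundary, where $G$ is the mapping torus of $\Theta$. Its leafwise tangent bundle has a trivial Lagrangian subbundle, so $A_1$ is over $M$ by a constant map. The leaves of $\partial A_1$ are dense. By Lemma 2.4(2), we may add a collar and assume that they are overtwisted.

Next let $V$ be a $2m$-dimensional parallelisable thickening of a wedge of at least two circles. Map it to $M$ so that $\pi_1(V)\to\pi$ is onto with non-trivial kernel. Embed $\pi_1(V)$ as a dense subgroup of $PSL(2,\mathbb R)$, and let $A_2\cong V\times S^1$ be the associated flat circle bundle.

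All but countably many leaves of $A_2$ are simply connected. The closure of the kernel of $\pi_1(V)\to\pi$ is a non-trivial normal subgroup of $PSL(2,\mathbb R)$, so it is the whole group. Thus the leaves of $\widetilde A_2$ are dense. Let $N$ be the interior of $A_2$, let $N_1$ be the part over a slightly smaller thickening, and let $N_0$ be the interior of $N_1$. These sets satisfy (R2) and (R3).

Finally put $U_0=W\times D^4$ and $A_3=U_0\times S^1$, with the product foliation. It is over $M$ through $W$.

*Step 2: Haefliger classes.* The classifying space $\mathcal B$ of cooriented codimension one Haefliger structures is 2-connected [Th1]. The foliation of $A_2$ lives on a 2-complex, and that of $A_3$ is pulled back from a circle. So their classifying maps are null-homotopic.

The foliation of $A_1$ is transversely affine, so its classifying map factors through $B(\mathbb R\rtimes\mathbb R_+)$, with the discrete topology on the group. The element $2\in\mathbb R_+$ acts on the rational vector space $H_i(\mathbb R;\mathbb Z)$ by $2^i$. Hence $B\mathbb R_+\to B(\mathbb R\rtimes\mathbb R_+)$ is a homology equivalence. Since $\mathcal B$ is simply connected, obstruction theory shows that the map to $\mathcal B$ factors up to homotopy through the projection to $B\mathbb R_+$. The map $G\to B\mathbb R_+$ factors through a circle. So the classifying map of $A_1$ is null-homotopic too.

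*Step 3: an exact foliation with concave boundary.* Take the disjoint union of the doubles of the $A_i$. By surgeries on spheres of dimension at most $q$ we obtain a closed manifold $X_0$ with a $(q+1)$-connected map to $M$ [BCS, Proposition 2.6]. The $A_i$ have spines of dimension at most $q+4$, so these surgeries can avoid them.

The map $SO(2m+1)/U(m)\to SO/U$ is $(2m+1)$-connected. So the stable complex structure of $X_0$ is induced by an almost contact structure extending those on the $A_i$. By Step 2 and Theorem 2.2, the three foliations extend over $X_0$, with dense leaves in the complement of the $A_i$. Every leaf meets this complement, so (R1) holds.

Apply Theorem 2.3 to the cobordism from $\partial A_3$ to $\partial A_1$, with $\partial A_3$ concave. Put $\Sigma=\partial U_0$, and choose an overtwisted contact form on $\Sigma$ in its natural formal class. By Lemma 2.4(1), we can add collars so that the concave end is the constant family $\Sigma\times S^1$ and the convex end matches $\partial A_1$. The collars also undo the homotopy of Theorem 2.3 on the boundary. Gluing in a rescaled copy of $A_1$, we obtain an exact foliation over $M$ on
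$$X^\circ=X_0\setminus\operatorname{int}A_3 .$$

*Step 4: the hypersurface.* Apply Theorem 3.1 in the symplectisation of $\Sigma$. This gives sections $\sigma_k$ which are uniformly transverse along the contact structure. By the theorem of Giroux and Mohsen [Gi, Théorème 10], for large $k$ the function $\arg\sigma_k$ defines a supporting open book on $\Sigma$. Its page $P$ is a Weinstein filling of its binding $K$.

Extend $\sigma_k$ over the collar of $\partial X^\circ$, independently of the $S^1$-coordinate, and cut it off. Perturb it slightly by Theorem 3.1 to obtain a Donaldson hypersurface $Q\subset X^\circ$.

The boundary of $Q$ is concave. Linear interpolation of the sections joins it to $K\times S^1$ through leafwise contact manifolds. We can therefore add a collar, as in Lemma 2.4(1), and glue in a rescaled copy of $P\times S^1$. This gives a closed exact foliation $X$. Pushing $P$ into the symplectisation of $\Sigma$ exhibits $X$ as a submanifold of $X_0$ with trivial normal bundle, so $X$ is over $M$.

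*Step 5: the three properties.* Consider $\log|s_k|^2$ on $X^\circ\setminus Q$. By Donaldson's computation of the Hessian [Do, IMP], its critical points have index at least $m$. The critical points of its restriction to the boundary have index at least $m-1$. So $X^\circ$ is obtained from $Q\cup\partial X^\circ$ by attaching cells of dimension at least $m$.

The pairs $(\Sigma,P)$ and $(U_0,\Sigma)$ are $(m-1)$-connected, because $P$ and $W$ are Weinstein. Hence $(X_0,X)$ is $(m-1)$-connected, which proves (1). The inclusion $W\to U_0$ can be deformed into $P$, which proves (3).

By Stokes' theorem, no leaf of $Q$ stays inside the collar of $\partial X^\circ$: such a leaf would be compact with only concave boundary. So every leaf of $X$ reaches the part of $Q$ away from the boundary. There the proof of Lemma 3.5 applies, and (2) follows. ∎

## 5. A normal map of degree one

A Donaldson hypersurface $Z\subset X$ is null-bordant over $M$. We correct this by finding the page $W$ in a leaf of $Z$ and regluing by the monodromy.

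Attach a Weinstein handle to $W$ along the boundary of the cocore of each $q$-handle, and call the result $W^+$. Each cocore and the corresponding new core form a Lagrangian sphere $w_i$. Folding the cores onto the cocores gives a retraction $\varrho\colon W^+\to W$ under which the $w_i$ are null-homotopic. Since $TW^+$ is stably trivial along each $w_i$, the retraction is covered by a stable complex isomorphism extending the identity on $W$.

**Lemma 5.1.** *For all large $k$ there is a Donaldson hypersurface $Z\subset X$, with constants independent of $k$, such that a leaf of $Z$ contains a symplectic copy of $W^+$ up to scaling. This embedding has trivial holonomy and is homotopic to $j\circ\varrho$ in the leaf of $X$. It induces the given structure over $M$ on $W$.*

*Proof.* By [CE], there is a Stein manifold with exhausting function $\phi\ge0$ whose critical values are below $1$, such that $\{\phi\le1\}$ is Weinstein homotopic to $W^+$. This sublevel set contains a rescaled copy of $W^+$. On the product with $\mathbb C$ put $\psi=\phi+|z|^2$ and $U=\{\psi\le5\}$.

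The domain $U$ is subcritical. By Gromov's $h$-principle [EMi, Chapter 12], a rescaled copy of $U$ embeds symplectically in a leaf of $X$, in the formal class given by $j\circ\varrho$. We can make the embedding exact by adjusting the periods of $\lambda$ along the 1-handles.

Rescale $\lambda$ and change it by a leafwise exact form. We may then assume that $U$ has a foliated neighbourhood $U\times(-1,1)$ on which $\lambda$ is the Stein form. We normalise so that holomorphic sections on $U$ are holomorphic functions, with norm $|\cdot|e^{-k\psi/2}$.

Donaldson's construction can be run with holomorphic peak sections [Do, Proposition 34], which exist on Stein manifolds by [GP, Lemma 3.1]. It gives bounded holomorphic sections $\sigma_k$ on $U$ which are uniformly transverse on $\{\psi\le4\}$. After adding a tiny constant, $0$ is a regular value of $\sigma_k$ on $\{z=0\}$.

Extend $\sigma_k$ by fixed cut-off functions and perturb it slightly by Theorem 3.1. Since $\sigma_k$ is already uniformly transverse on $\{\psi\le4\}$, we may cut off the perturbation near $\{\psi\le3\}\times\{0\}$. Let $s_k$ be the resulting section and $Z$ its zero set.

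In the leaf containing $U$, consider
$$s_k+t\,\chi(\psi)\,z,\qquad |t|\le2e^{k},$$
where $\chi=1$ for $\psi\le5/2$ and $\chi=0$ for $\psi\ge3$. For $\psi\ge5/2$ the added term is exponentially small in $C^1$. For $\psi\le5/2$ the zero set is holomorphic, and it is smooth for all but finitely many $t$.

Join $0$ to some $t$ with $|t|\ge e^k$, avoiding these values. This gives a compactly supported isotopy of symplectic hypersurfaces. On $\{\psi\le3/2\}$ the function $\sigma_k/t$ is exponentially small. So the last hypersurface contains a graph which is $C^1$-close to $\{z=0,\ \phi\le1\}$. Moser's argument gives the required embedding. ∎

For a $q$-connected manifold $M'$ over $M$ of degree one, write
$$K(M')=\ker\big(H_q(\widetilde M')\to H_q(\widetilde M)\big)\cong\pi_{q+1}(M,M')$$
for the surgery kernel. Here and below, $q$-connected refers to the map to $M$. The kernel is a finitely generated $\mathbb Z[\pi]$-module [Wa].

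**Proposition 5.2.** *Regluing $Z$ along $W$ by one of $h^{\pm1}$ gives an exact foliation $M_1$ over $M$, which is $q$-connected and is bordant over $M$ to the identity. The module $K(M_1)$ is generated by local classes of radius $r_0+1$, lying in leaves disjoint from $W$.*

*Proof.* The open book presents $M$ as two copies of $W\times I$, glued by $h$ on one face and by the identity elsewhere. Attach $(W\times I)\times[0,1]$ to $(Z\sqcup M)\times[0,1]$, joining a bicollar of $W\subset Z$ to one of these copies.

The two embeddings of $W$ induce the same structure over $M$, so this is a bordism over $M$. Its other end is $Z$ reglued by $h^{\pm1}$, with the stable complex structure of the exact foliation from Lemma 2.1. Moreover $Z$ bounds a regular level set of $\arg s_k$ in $X$. Hence $M_1$ is bordant over $M$ to the identity.

By Corollary 3.3 and Proposition 4.1(1), the map $Z\to M$ is $q$-connected. For the same reasons, its kernel in degree $q$ is generated by local classes. We displace these classes slightly, off the leaf of $W$.

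Put $E=Z\setminus W$. Both $Z$ and $M_1$ are obtained from $E$ by attaching cells of dimension at least $q+1$, dual to the handles of $W$. So $M_1$ is $q$-connected. Its kernel is generated by the displaced local classes and the boundaries of the $(q+1)$-cells of $(Z,E)$.

These boundaries are homologous in $\widetilde E$ to $w_i^+-w_i^-$, where $w_i^\pm$ are copies of $w_i$ in nearby leaves above and below. The sphere $w_i$ is null-homotopic in its leaf of $X$, and a null-homotopy lifts to nearby leaves. By Corollary 3.3(2), applied in those leaves, each $w_i^\pm$ is a sum of local classes. ∎

## 6. Surgery in the leaves

Fix $r\ge\max(r_0,R(1))+2$. Every leafwise ball of radius $r-1$ then contains a block. Only finitely many radii occur below, all independent of $k$. We fix $k$ large enough for all of them.

### 6.1. Transvections along a leaf

Let $F$ be a connected open subset of a leaf of $Z$, and let $\widehat F$ be its stable unitary frame bundle. The $\mathbb Z[\pi_1F]$-module $\pi_q(\widehat F)$ carries the equivariant intersection pairing of $F$.

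Lagrangian spheres define elements of this module through their natural framings, and local classes do so through the Milnor framing. By the Smale–Hirsch theorem, each element determines a regular homotopy class of framed immersions of $S^q$ in a thin neighbourhood of $F$.

A Dehn twist along a vanishing cycle of a block $B\subset F$ preserves the Milnor framing. It therefore acts on $\pi_q(\widehat F)$ by the Picard–Lefschetz formula. Since $H_q(B)$ is unimodular, an element of $\Gamma$ acts in the given way on the span of $H_q(B)$ and trivially on its orthogonal complement. In particular the formula (M2) holds on all of $\pi_q(\widehat F)$.

**Lemma 6.1.** *There is a constant $D$ with the following property. Let $\mathcal T$ be a path-connected subset of a leaf $L$ of $X$, and let $y_0,y\in\mathcal T$ be at distance at least $D$. Let $(e,e^*)$ be a hyperbolic pair in $B_L(y_0,r)$, and let $x$ be a local class in $B_L(y,r)$. Let $F$ be the component containing $e$ of the intersection of $Z$ with the $D$-neighbourhood of $\mathcal T$.*

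*Then $x$ lies in $F$. For a suitable base path in $F$, some product of Dehn twists in $F$ acts on $\pi_q(\widehat F)$ as $E_{e,x}$.*

*Proof.* Put $D_0=R(r+1)+r+1$ and $D=D_0+R(D_0+r)$. Follow a path in $\mathcal T$ from $y_0$ towards $y$, and stop at the first point at distance $D_0$ from $y$. Choose points $y_0,\dots,y_n$ along it, ending at this point, with consecutive distances at most one. Choose hyperbolic pairs $(e_i,e_i^*)$ in $B_L(y_i,r)$, starting with $(e,e^*)$.

By Lemma 3.2, consecutive pairs can be homotoped into a common block which is disjoint from $B_L(y,r)$. By (M1) there is a product $\gamma$ of Dehn twists with $\gamma(e)=e_n$ and $\gamma(x)=x$.

The classes $e_n$ and $x$ have disjoint supports, and they can be homotoped into a common block in $B_L(y,R(D_0+r))$. By (M2), twists in that block realise $E_{e_n,x}$. Now $\gamma^{-1}E_{e_n,x}\gamma=E_{e,x}$. ∎

### 6.2. Realising framed links

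Let $M'$ be obtained from $Z$ by regluing along finitely many compact pieces of leaves. Suppose that it has a $q$-connected structure over $M$ of degree one, which agrees with that of $Z$ away from these pieces.

A framed $q$-sphere in $M'$ is *admissible* if the structure over $M$ extends over the trace of the surgery. A sum of local classes is admissible, because each summand is null-homotopic, compatibly with its framing, in a ball of $X$.

Admissible spheres with the same class in $K(M')$ are regularly homotopic as framed spheres [Wa, Theorem 1.1]. A regular homotopy between two framed links has intersection and self-intersection numbers
$$\ell_{ij}\in\mathbb Z[\pi]\quad(i<j),\qquad \mu_i\in\mathbb Z[\pi]/\{g-(-1)^{q+1}g^{-1}\}.$$
If these vanish, the Whitney trick in $M'\times I$ gives a framed concordance. The links are then isotopic by [Hu].

**Proposition 6.2.** *Let $T_1,\dots,T_l$ be a link of admissible framed spheres in $M'$. Suppose that each represents either zero or a local class of radius $r-1$ in a leaf which has not been reglued.*

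*Then there are Lagrangian spheres $S_i$ in distinct leaves and signs $\epsilon_i$ such that the link of the $S_i$, with their $\epsilon_i$-framings, is isotopic to the link of the $T_i$. Each $S_i$ represents a sum of local classes in the frame bundle of its leaf. For $q$ odd the signs may be prescribed.*

*Proof.* Call a leaf of $X$ *good* if it contains none of the reglued pieces and none of the exceptional components in (R2). All but countably many leaves are good. After small displacements, we may assume that the class $x_i$ of $T_i$ is supported in a good leaf $L_i$, and that these leaves are distinct. If $x_i=0$, we choose $L_i$ freely.

*Step 1: regions with trivial image in $\pi$.* Let $\Lambda_i$ be a path component of $L_i\cap N_1$ which meets $N_0$. Let $\mathcal T_i$ be the union of its closure in $L_i$ with a shortest path in $L_i$ from the centre of $x_i$ to that closure. We claim that the $D$-neighbourhood of $\mathcal T_i$ in $L_i$ lifts to $\widetilde X$.

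Lift $\mathcal T_i$. We must show that its translates are at mutual leafwise distance greater than $2D$. By (R2), the translates of the lift of $\Lambda_i$ are at distance at least a constant times $\sqrt k$. This settles all points within distance $6D$ of $\Lambda_i$.

On the remaining part of the path, distance to $\Lambda_i$ is arc length. So two of its points which are within $2D$ in $L_i$ are also within $2D$ along the path. They give a loop of length at most $4D$, which is trivial in $\pi$. This proves the claim.

*Step 2: parallel cycles.* Choose a short transversal $y(t)$ in $N_0$ through a further good leaf. Choose a block $B$ within distance $r-1$ of $y(0)$, and a hyperbolic pair $(a,b)$ in $B$. Displacing $B$ to nearby leaves gives a slab $B\times(-\delta,\delta)\subset M'$ and classes $a(t),b(t)$.

Fix lifts of the transversal and of the $\mathcal T_i$. If $y(t)\in\Lambda_i$, comparing the lifts assigns to $t$ a *label* in $\pi$. By (R3), for each $i$ and each $g\in\pi$ the values of $t$ with $y(t)\in\Lambda_i$ and label $g$ are dense. Different values of $t$ lie in different plaques, so the corresponding points are much further apart than $D$ in $L_i$.

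*Step 3: first approximation.* For each $i$ choose values $t_0,t',t''$ of label $1$ in $\Lambda_i$, in plaques far from $x_i$. Put $e=a(t_0)$, and let $F_i$ be the set given by Lemma 6.1. By Step 1, the map $\pi_1(F_i)\to\pi$ is trivial.

By (M3), the class $v=b(t_0)\pm a(t_0)$ is represented by a Lagrangian sphere, and $v\cdot e=\pm1$. If $x$ is a local class disjoint from these cycles, then $E_{e,\pm x}$ sends $v$ to $v+x$ for one choice of sign. The new class again has intersection number $\pm1$ with $e$. So Lemma 6.1 lets us add any finite collection of local classes which are centred on $\mathcal T_i$ and far apart.

Adding $-b(t')$, $\mp a(t'')$ and $x_i$, we get a Lagrangian sphere $S_i\subset F_i$ representing $x_i$ in $K(M')$. Choose signs $\epsilon_i$ and framed regular homotopies from $T_i$ to $S_i$. It remains to change the $S_i$ so that the invariants vanish.

*Step 4: changing the invariants.* Fix $i\le j$ and $g\in\pi$. Choose an interval $J$ such that $B\times J$ is disjoint from all the present spheres and from the cycles already used. Choose
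$$t_1<t_2<t_3<t_4\quad\text{in }J,$$
with $t_1,t_3$ of label $1$ in $\Lambda_i$ and $t_2,t_4$ of label $g$ in $\Lambda_j$. As in Step 3, add $a(t_1)-a(t_3)$ to $S_i$ and add $b(t_2)-b(t_4)$ to $S_j$. Call the new Lagrangian spheres $S_i'$ and $S_j'$.

In a thin neighbourhood of $F_i$, the sphere $S_i'$ is framed regularly homotopic to the connected sum of $S_i$ with spheres representing the added classes. The same holds for $S_j'$. Only compact parts of the $F_i$ are involved, so these neighbourhoods can be taken disjoint for different indices. By Step 1, these homotopies contribute only multiples of $1\in\pi$ to $\mu_i$ and $\mu_j$.

Now slide the sphere $a(t_1)$ through the slab up to $a(t_3)$. It crosses $b(t_2)$ with algebraic multiplicity $a\cdot b=1$, and every crossing has the same group element $g^{\pm1}$. It misses the connecting tubes by general position, since $q\ge2$.

The two copies of $a$ have equal labels and opposite orientations, so they can then be cancelled. So can the two copies of $b$. These cancellations contribute only multiples of $1$ to the self-intersection numbers.

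Thus the operation changes $\ell_{ij}$, or $\mu_i$ if $i=j$, by $\pm g^{\pm1}$. All its other effects are multiples of $1$ in the $\mu$'s. Replacing $a$ by $-a$ reverses the sign. After finitely many operations, every $\ell_{ij}$ is zero and every $\mu_i$ is a multiple of $1$.

*Step 5: the coefficient of $1$.* If $q$ is even, this coefficient lies in $\mathbb Z/2$. By (D2) we can make it zero by choosing $\epsilon_i$.

Suppose that $q$ is odd, and perform Step 4 with $i=j$ and $g=1$. Twice the change in the coefficient is the coefficient of $1$ in the intersection number of the regular homotopy with its framed push-off. By (D3), we may instead use a push-off which is transverse to the leaves at both ends.

The homotopy near $F_i$ then contributes nothing, since it can be displaced transversely off itself. What remains is the linking number of the cycle
$$a(t_1)-a(t_3)+b(t_2)-b(t_4)$$
with its transverse push-off. The cycle bounds two cylinders in the slab. Counting intersections with them gives $\pm(a\cdot b-b\cdot a)=\pm2$.

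So the operation changes $\mu_i$ by exactly $\pm1$, with either sign available, and it affects no other invariant. Repeating it makes $\mu_i=0$. ∎

## 7. Proof of Theorem 1.2

We first recover the manifold, then the stable class of $\varphi$, and finally its unstable class.

*The manifold.* By Proposition 5.2 there is a bordism $Y$ over $M$ from $M_1$ to $M$. After surgery in its interior, $Y\to M$ is $(q+1)$-connected. Then $Y$ is $q$-connected relative to either end. By handle trading (see [BCS, Theorem 2.18]), it is built on $M_1$ from handles of index $q$ and $q+1$.

The $q$-handles are attached trivially. Since $\pi_q(M_1)\to\pi_q(M)$ is onto, their cores close up to spheres which are null-homotopic in $M$. Surgery on these spheres replaces each $q$-handle by a $(q+1)$-handle. So we may assume that $Y$ is the trace of surgery on a link of admissible framed spheres. The classes of these spheres generate $K(M_1)$.

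Let $x_1,\dots,x_n$ be local classes generating $K(M_1)$. Take the connected sum of $Y$ with $n$ copies of $S^{q+1}\times S^{q+1}$, which adds $n$ Hopf pairs to the link. Slide one sphere of the $i$-th pair over the old components so that it represents $x_i$. Then slide the old components over these spheres so that they represent zero.

Proposition 6.2 now applies. Regluing $M_1$ by the twists $\tau_{S_i}^{\epsilon_i}$ gives an exact foliation $M_2$ over $M$, and the trace of these surgeries is diffeomorphic to $Y$ relative to $M_1$. In particular $M_2$ is diffeomorphic to $M$, and $K(M_2)=0$. Let $\varphi'$ be the almost contact structure of this foliation.

*The stable class.* The manifold $Y$ has two stable complex structures which agree on $M_1$. One is pulled back from $M$, and restricts to $\xi$ on $M$. The other is given by (D1), and restricts to the stabilisation of $\varphi'$. Their difference is a map $Y/M_1\to SO/U$.

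By Atiyah duality, the map $M_+\to Y/M_1$ is dual to the boundary map of the pair of Thom spectra of the normal bundle over $(Y,M)$. This boundary map is null-homotopic, since $Y$ retracts to $M$ compatibly with the normal bundle. As $SO/U$ is an infinite loop space, the difference vanishes on $M$. Hence $\varphi'$ and $\varphi$ are stably homotopic.

*The unstable class.* By [BCS, Lemma 2.17], $\varphi$ is obtained from $\varphi'$ by connected sum with a stably standard almost contact sphere. Such spheres form a cyclic group, which is finite for $q$ even.

On a closed stably complex $(2q+2)$-manifold, the obstruction to destabilising the structure over the last cell is $\frac12(\chi-c_{q+1})$ times a generator [Ka]. Compare $S^{q+1}\times S^{q+1}$ with $S^{2q+2}$. It follows that a generator $\mathfrak g$ is the boundary of the punctured manifold $S^{q+1}\times S^{q+1}$, with stably trivial complex tangent bundle.

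Apply Proposition 6.2 to a trivial framed link in $M_2$. This gives Lagrangian spheres which, with their $\epsilon$-framings, form a trivial framed link. Reglue along one of them by $\tau^{2\epsilon}$. This is surgery on a trivially framed unknot and a parallel copy which links it once. So the manifold is unchanged, and the trace is $(M_2\times I)\#(S^{q+1}\times S^{q+1})$.

The summand can be chosen with stably trivial complex tangent bundle. For $q$ even this is automatic, since $\pi_{q+1}(BU)=0$. For $q$ odd, its homology is generated by the matching sphere, on which the bundle is trivial, and by a sphere passing over the first handle. We change the latter by an element of $\pi_{q+1}(M_2)$ so that it becomes null-homotopic in $M$. This does not affect the intersection form, so the Whitney trick splits off the new summand. The bundle is trivial on it, because the stable complex structure of the trace is pulled back from $M$.

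By (D1), the regluing adds $\epsilon\mathfrak g$ to the almost contact structure. For $q$ odd we can prescribe $\epsilon$. For $q$ even the group is finite, and a sufficiently large trivial link has arbitrarily many components of one sign. In both cases we reach $\varphi$. We have now constructed an exact foliation $(\mathcal F,\lambda)$ on $M$ satisfying (2).

*The remaining assertions.* By Lemma 3.5, the leaves of $Z$ are dense. We have only reglued along finitely many compact pieces of leaves, so the leaves of $\mathcal F$ are dense too.

Finally, extend $\lambda$ to a 1-form on $M$, and choose a closed 2-form $\omega_a$ representing $a$. For large $C$, the form $\omega=\omega_a+C\,d\lambda$ is symplectic on the leaves and defines the same homotopy class of almost contact structures as $d\lambda$. ∎
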